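\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cz}{\mathbb{C}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\WRes}{\mathrm{WRes}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Noncommutative residue on filtered manifolds]{On the Noncommutative Residue of \\ Projections on Filtered Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

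\begin{abstract}
By a theorem of Wodzicki, classical pseudodifferential projections on a closed manifold have zero noncommutative residue. We prove that the same holds in the Heisenberg calculus of any closed filtered manifold, and in its projective version, with no condition on the dimension, the orientation or the osculating groups. This answers a question of Ponge. It also shows that the eta function of every self-adjoint Rockland differential operator is regular at zero. The proof writes the residue as the pairing of a $K$-class with a cyclic cocycle, deforms the osculating groups to abelian ones, and concludes with an argument from the calculus of variations.
\end{abstract}

\maketitle

\section{Introduction}

The eta function of a self-adjoint elliptic operator on a closed manifold $X$ could a priori have a pole at zero, with residue proportional to the noncommutative residue of the positive spectral projection. That the pole is absent was shown by Atiyah, Patodi and Singer \cite{APS76} in odd dimensions and by Gilkey \cite{Gi81} in even dimensions. Wodzicki \cite{Wo84} proved that the residue of every classical pseudodifferential projection is zero. Perrot \cite{Pe11} later showed that the residue is even trivial in the periodic cyclic cohomology of the symbols of order zero.

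The residue sees only the germ of a kernel along the diagonal. It therefore makes sense for the projective pseudodifferential operators of Mathai, Melrose and Singer \cite{MMS05,MMS06}, whose symbols take values in an Azumaya bundle. Seiler and Strohmaier \cite{SS10} proved that it vanishes on projective projections if $X$ is oriented and of odd dimension. They use twisted $K$-theory to reduce the statement to Dirac operators.

Hypoelliptic operators, such as those of contact, CR and parabolic geometry, require a different calculus. It is attached to a filtration of $TX$, and its principal symbols are convolution operators on nilpotent groups \cite{BG88,vEY19}. A noncommutative residue for this calculus was constructed by Ponge \cite{Po07} when the filtration is given by a hyperplane bundle, and by Dave and Haller \cite{DH20} in general. Ponge \cite{Po08} used residues of projections to define invariants of CR and contact manifolds. He asked whether the residue of a projection is always zero or is a non-trivial topological invariant of its symbol. For the Szeg\H{o} projections of a contact manifold it is zero by a theorem of Boutet de Monvel \cite{BdM06}. Perrot's methods have been carried over to the calculus of a foliation, where the nilpotent groups are abelian \cite{PR14}. To our knowledge the general question has remained open. In particular, Haller \cite[Section 2]{Ha25} obtains regularity at zero for the eta function of a Rockland operator under a parity condition, and in general has to define the eta invariant as a finite part.

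We show here that the residue vanishes on all projections of order zero, for every closed filtered manifold and in the projective setting (Theorem \ref{thm:vanish}). Consequently Ponge's invariants are all zero, and the eta function of a self-adjoint Rockland differential operator is always regular at zero. The trivial filtration gives the theorem of \cite{SS10} without the assumptions on dimension and orientation. Our comparison here is with the preprint of 2010, and we claim no priority for this special case; the main point is that the filtration is arbitrary. None of the vanishing theorems above is used in the proof.

There are three steps. First, the residue of a projection is expressed as the pairing of a $K$-class on the tangent groupoid with a cyclic $2$-cocycle. This rests on the description of the calculus by Debord and Skandalis \cite{DS14} and van Erp and Yuncken \cite{vEY19}; Couchet and Yuncken \cite{CY24} gave a related formula for the residue at the critical order. Second, we scale the Lie brackets of the nilpotent groups to zero. The $K$-class extends over this deformation by an argument of Nistor \cite{Ni03}, which van Erp \cite{vE10} applied to index theory, and we show that the pairing stays constant. Third, at the abelian end the pairing is the residue at $t=0$ of a one-form in the dilation parameter $t$. We prove that this form is the differential of a Laurent polynomial. For this we adapt Takens' solution \cite{Ta79} of the global inverse problem of the calculus of variations to Lagrangians with polynomial coefficients.

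\section{Filtered manifolds and convolution bundles}

Throughout, $X$ is a closed connected manifold of dimension $n\ge1$ with a smooth positive density $dx$. A projection is an idempotent, not necessarily self-adjoint.

\subsection{Filtered manifolds}

A filtration of $X$ is a chain of subbundles $0=H^0\subset H^1\subset\dots\subset H^r=TX$ such that the bracket of a section of $H^i$ with a section of $H^j$ is a section of $H^{i+j}$, where $H^j=TX$ for $j>r$. The fibres of $V=\bigoplus_j H^j/H^{j-1}$ are then graded nilpotent Lie algebras, whose isomorphism type may vary with the point. Let $\delta_t$ be multiplication by $t^j$ on the $j$-th summand of $V$ or $V^*$, and let $Q=\sum_j j\,\mathrm{rank}(H^j/H^{j-1})$. For $s\in[0,1]$ we write $v\cdot_s w$ for the Baker--Campbell--Hausdorff product of the bracket $s[\,\cdot\,,\cdot\,]$. For $s=1$ this gives the osculating groups, and for $s=0$ it is addition. The $\delta_t$, $t>0$, are automorphisms of all these groups, and the Lebesgue measure $dv$ induced by $dx$ is a Haar measure for each of them.

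Identify $V$ with $TX$ by splitting the filtration. Choose a connection preserving the grading and let $\exp_x:V_x\to X$ be its exponential map. By \cite{vEY17}, see also \cite[Section 3]{vEY19}, the union
$$\TT X=(V\times\{0\})\sqcup(X\times X\times\rz^\times)$$
of the osculating groups and a family of pair groupoids is a Lie groupoid. A chart around $t=0$ and the units is given by
\begin{equation}\label{eq:chart}
(x,v,t)\mapsto(x,\exp_x\delta_tv,t)\quad(t\ne0),\qquad (x,v,0)\mapsto(x,v,0).
\end{equation}
(Depending on conventions, the bracket on $V$ has to be replaced by its negative. This plays no role below.) We only use $t\ge0$.

Let $v,w\in V_x$, and let $s,t>0$ with $st$ small. Put $y=\exp_x(s\delta_tw)$ and $z=\exp_x(s\delta_tv)$, and let $\Pi:V_x\to V_y$ be parallel transport along the geodesic. Define $\nu=\nu(x,v,w,s,t)\in V_x$ by $z=\exp_y(s\delta_t\Pi\nu)$.

\begin{lemma}\label{lem:nu}
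The map $\nu$ extends smoothly to $s=0$ and to $t=0$, with $\nu|_{s=0}=v-w$ and $\nu|_{t=0}=w^{-1}\cdot_sv$. Its Taylor coefficients at $s=0$, and those at $t=0$, are polynomials in $(v,w)$. Likewise $v$ is a smooth function of $(x,\nu,w,s,t)$ up to $s=0$ and $t=0$.
\end{lemma}

\begin{proof}
For $s=1$ the point $(y,\Pi\nu,t)$ represents $(x,y,t)^{-1}(x,z,t)$ in the chart \eqref{eq:chart}. This gives smoothness and the value at $t=0$ for $s=1$. In general
$$\nu(x,v,w,s,t)=s^{-1}\nu(x,sv,sw,1,t)=s^{-1}\delta_t^{-1}\nu(x,s\delta_tv,s\delta_tw,1,1).$$
The middle expression is smooth because $\nu(x,0,0,1,t)=0$. Taylor's formula applied to the last one gives the value at $s=0$ and the polynomial dependence. For $v$ use the multiplication of $\TT X$ in the same way.
\end{proof}

\subsection{Convolution bundles}

We use the following notion from \cite{SS10}. A \emph{$*$-convolution bundle} is a vector bundle $F$ over a neighbourhood of the diagonal in $X\times X$ with associative products $F_{(x,y)}\otimes F_{(y,z)}\to F_{(x,z)}$ and an involution $F_{(x,y)}\to F_{(y,x)}$. It is required that $X$ is covered by open sets $U$ such that $F$ has a trivialization over $U\times U$ in which these operations are the product and the adjoint in $\Mat(k)$. The basic example is $E\boxtimes E^*$ for a hermitian vector bundle $E$.

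The restriction $\calA$ of $F$ to the diagonal is an Azumaya bundle, and every Azumaya bundle arises in this way. It has a fibrewise trace, and $\tr(fg)=\tr(gf)$ for $f\in F_{(x,y)}$ and $g\in F_{(y,x)}$ with $x,y$ close. We fix a smooth section $\kappa$ of $F$ with $\kappa(x,x)=1$. Near the diagonal it is invertible, and $F_{(x,y)}=\calA_x\kappa(x,y)$. Note that $\Mat_N(F)$ is again a $*$-convolution bundle.

\section{Projective Heisenberg operators}

\subsection{Pseudodifferential operators on filtered manifolds}

We recall the calculus of van Erp and Yuncken \cite{vEY19}. Consider properly supported smooth families $\PP$ of distributions on the range fibres of $\TT X$. For $t\ne0$ the restriction $\PP_t$ is the kernel of an operator on $X$, and $\PP$ is determined by these kernels. We call $\PP$ \emph{smooth} if it is given by a smooth density on $\TT X$. It has \emph{order zero} if $(\PP_{\lambda t}-\PP_t)_t$ is smooth for every $\lambda>0$. The class $\Psi^0_H(X)$ consists of the operators $\PP_1$ with $\PP$ of order zero. The following facts are proved in \cite{vEY19}.
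\begin{itemize}
\item[(i)] A family of order zero is smooth away from the units.
\item[(ii)] The family $(\PP_{\lambda t}-\PP_t)_t$ depends smoothly on $\lambda$. In particular $D\PP:=t\partial_t\PP_t$ is smooth.
\item[(iii)] The families of order zero form an algebra under convolution, which for $t\neq0$ is composition. The smooth families are a two-sided ideal.
\end{itemize}
For $H^1=TX$ one obtains the classical operators of order zero. If $H^1$ is a hyperplane bundle and $H^2=TX$, one obtains the Heisenberg calculus of \cite{BG88}: both classes are characterized by an expansion of the kernel into homogeneous and logarithmic terms, cf.\ \cite[Section 3]{DH20} and \cite[Section 2]{Po08}.

\subsection{The projective calculus and its residue}

Multiplication by a smooth function on $X\times X$ preserves the families of order zero. So the next definition does not depend on the trivializations.

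\begin{definition}
The space $\Psi^0_H(X,F)$ consists of the distributional sections of $F$ that are smooth off the diagonal and are given near the diagonal, in the trivializations of $F$, by matrices over $\Psi^0_H(X)$. Its quotient by the smooth sections is denoted by $L^0_H(X,F)$.
\end{definition}

Representatives supported close to the diagonal can be composed, and this makes $L^0_H(X,F)$ an algebra. We define $F$-valued families of order zero in the same way, and always take them supported close to the diagonal. By a partition of unity, every class in $L^0_H(X,F)$ is represented by $\PP_1$ for such a family. We write its kernels with respect to $dy$ as
\begin{equation}\label{eq:amplitude}
\PP_t(x,\exp_xv)=t^{-Q}a(x,\delta_t^{-1}v,t)\,\kappa(x,\exp_xv).
\end{equation}
The amplitude $a$ is a smooth family of $\calA_x$-valued distributions on $V_x$, with compact support for $0\le t\le1$. It is a smooth function precisely if $\PP$ is smooth.

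The support of $\PP_t$ shrinks to the diagonal as $t\to0$. Hence the germs at $t=0$ of families of order zero form an algebra $\calP$. The smooth germs form an ideal $\calJ$, and $D:\calP\to\calJ$ is a derivation.

\begin{lemma}\label{lem:quotient}
The map $\PP\mapsto\PP_1$ induces an isomorphism $\calP/\calJ\cong L^0_H(X,F)$.
\end{lemma}

\begin{proof}
All $\PP_t$ with $t>0$ have the same class, so the map is a well-defined surjective homomorphism. Suppose that $\PP_1$ is smooth. Let $p(x,\xi,t)$ and $q(x,\xi,t)$ be the Fourier transforms of the amplitudes of $\PP$ and $D\PP$. Both are smooth functions, and $q$ and $p(x,\xi,1)$ are rapidly decreasing in $\xi$ with all derivatives. Since $\lambda\partial_\lambda\,p(x,\delta_\lambda\xi,\lambda t)=q(x,\delta_\lambda\xi,\lambda t)$, we have
$$p(x,\xi,t)=p(x,\delta_{1/t}\xi,1)-\int_1^{1/t}q(x,\delta_\lambda\xi,\lambda t)\,\frac{d\lambda}{\lambda},\qquad 0<t\le1.$$
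For $\lambda\ge1$ we have $|\delta_\lambda\xi|\ge\lambda|\xi|$ in a graded Euclidean norm. Differentiating the formula only produces powers of $\lambda$, $1/t$ and $\xi$. So $p$ and all its derivatives decrease rapidly in $\xi$, uniformly in $t$, and $\PP$ is smooth.
\end{proof}

For $\KK\in\calJ$ with amplitude $a$, the function
$$\int_X\tr\KK_t(x,x)\,dx=t^{-Q}\int_X\tr a(x,0,t)\,dx$$
has a Laurent expansion at $t=0$. Let $\tau(\KK)$ be its constant term. Then
\begin{equation}\label{eq:tau}
\tau(D\KK)=0,\qquad \tau([\PP,\KK])=0\qquad(\KK\in\calJ,\ \PP\in\calP).
\end{equation}
The first identity holds because $t\partial_t$ removes constant terms. The second reduces, by a partition of unity, to the cyclicity of the operator trace at fixed $t>0$.

\begin{proposition}\label{prop:wres}
Let $P\in L^0_H(X,F)$ be the class of $\PP\in\calP$. Then
$$\WRes(P):=\tau(D\PP)$$
is well-defined and is a trace on $L^0_H(X,F)$. If $\langle v\rangle$ is a $\delta_t$-homogeneous norm, the kernel of $P$ satisfies, as $v\to0$,
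$$P(x,\exp_xv)\,\kappa(x,\exp_xv)^{-1}=\sum_{j=0}^{Q-1}k_j(x,v)-c_P(x)\log\langle v\rangle+O(1)$$
with $k_j$ homogeneous of degree $j-Q$, and $\WRes(P)=\int_X\tr c_P(x)\,dx$.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:quotient}, \eqref{eq:tau} and the Leibniz rule. Let $a=\sum_{j\le Q}t^ja_j+O(t^{Q+1})$ be the amplitude of $D\PP$. For $v\ne0$ the kernel $\PP_t(x,\exp_xv)$ vanishes for small $t$. So the left hand side of the expansion equals $\int_0^1t^{-Q-1}a(x,\delta_t^{-1}v,t)\,dt$. For $j<Q$, extending the integral of the $j$-th term to $(0,\infty)$ gives a homogeneous function, with a bounded error. The term $j=Q$ gives $-a_Q(x,0)\log\langle v\rangle+O(1)$, and the remainder is bounded. Thus $c_P(x)=a_Q(x,0)$.
\end{proof}

So $\WRes$ is the integrated coefficient of the logarithmic singularity of the kernel. Up to a non-zero normalizing factor it is therefore the residue of \cite{Wo84} and \cite{SS10} for the trivial filtration, and that of \cite{Po07} and \cite[Section 7]{DH20} for $F=E\boxtimes E^*$.

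\section{The noncommutative residue in $K$-theory}

\subsection{Projections and derivations}

For an algebra $B$ let $B^+=B\oplus\cz$ be its unitization. Derivations and traces are extended by zero on $\cz$, and then to matrices. We write $K_0$ for the Grothendieck group of projections.

\begin{lemma}\label{lem:bianchi}
Let $\tau$ be a trace on $B$ with values in a vector space, and let $d_1,d_2,d_3$ be commuting derivations. For a projection $e\in\Mat_N(B^+)$ put $\omega_{ij}=e[d_ie,d_je]$.
\begin{itemize}
\item[(a)] $\tau(d_1\omega_{23}+d_2\omega_{31}+d_3\omega_{12})=0$.
\item[(b)] If $\tau d_1=\tau d_2=0$, then $e\mapsto\tau(\omega_{12})$ defines a homomorphism on $K_0(B^+)$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the second derivatives cancel, and what remains is the alternating sum of the products $d_ie\,d_je\,d_le$. Each $d_ie$ anticommutes with the involution $2e-1$. So do these products, and hence their traces vanish. Part (b) is the pairing of $K_0$ with the cyclic cocycle $\tau(a_0(d_1a_1\,d_2a_2-d_2a_1\,d_1a_2))$, see \cite[Section III.3]{Co94}.
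\end{proof}

We shall also use the usual lifting of projections in algebras of formal power series, cf.\ \cite{Fe96}. Let $I$ be the ideal of series without constant term. If $q^2-q\in I$, then
\begin{equation}\label{eq:lift}
\eps(q)=\tfrac12+(q-\tfrac12)\big(1+4(q^2-q)\big)^{-1/2},
\end{equation}
defined by the binomial series, is a projection congruent to $q$. Two congruent projections $e,e'$ are conjugate by $ee'+(1-e)(1-e')$. Reduction modulo $I$ is therefore an isomorphism on $K_0$.

Let $\theta\in S^1=\rz/2\pi\mathbb{Z}$. On the algebra $\calJ[e^{\pm i\theta}]$ we have the derivations $D$ and $\partial_\theta$, and the trace $\bar\tau=\int_{S^1}\tau\,d\theta$, which is annihilated by both. Put
\begin{equation}\label{eq:c}
c(e)=\bar\tau\big(e[De,\partial_\theta e]\big).
\end{equation}

\begin{proposition}\label{prop:loop}
For every projection $P\in L^0_H(X,F)$ there is a projection $e\in\Mat_2(\calJ[e^{\pm i\theta}]^+)$ with $c(e)=2\pi i\,\WRes(P)$.
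\end{proposition}

\begin{proof}
Let $\PP\in\calP$ represent $P$, so that $\PP-\PP^2\in\calJ$. For a polynomial $g$ we first show that
\begin{equation}\label{eq:poly}
\tau\big(g(\PP)D\PP\big)=\WRes(P)\int_0^1g(\lambda)\,d\lambda .
\end{equation}
The polynomial $h(\lambda)=\int_0^\lambda g-\lambda\int_0^1g$ vanishes at $0$ and $1$, so $h(\PP)\in\calJ$. By \eqref{eq:tau} we get $0=\tau(D(h(\PP)))=\tau(h'(\PP)D\PP)$, which is \eqref{eq:poly}.

For a variable $\lambda$ put $u_\pm=1+(e^{\pm i\theta}-1)\lambda$ and $R=(2-2\cos\theta)(\lambda-\lambda^2)$. Then $u_+u_-=1-R$. The column $\iota=(R,u_+)^T$ and the row $\varrho=(R,(1+R)u_-)$ satisfy $\varrho\iota=1$. Thus $E(\lambda,\theta)=\iota\varrho$ is a projection, congruent to $\mathrm{diag}(0,1)$ modulo $\lambda-\lambda^2$. Set $e=E(\PP,\theta)$. By the second identity in \eqref{eq:tau}, $c(e)=\bar\tau(g(\PP,\theta)D\PP)$ with
$$g=\tr\big(E[\partial_\lambda E,\partial_\theta E]\big)=\partial_\lambda(\varrho\,\partial_\theta\iota)-\partial_\theta(\varrho\,\partial_\lambda\iota).$$
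The function $\varrho\,\partial_\theta\iota$ equals $0$ at $\lambda=0$ and $i$ at $\lambda=1$. Hence the integral of $g$ over $[0,1]\times S^1$ is $2\pi i$, and \eqref{eq:poly} gives the result.
\end{proof}

\subsection{Deformation of the osculating groups}\label{sec:deform}

Let $Z=X\times S^1$. Denote by $\calS$ the Fr\'echet space of smooth functions $a(x,\theta,s,v)\in\calA_x$, where $(x,\theta)\in Z$, $s\in[0,1]$ and $v\in V_x$, that decrease rapidly in $v$ with all derivatives. It is an algebra under
$$(a*b)(v)=\int_{V_x}a(w)\,b(w^{-1}\cdot_sv)\,dw.$$
Let $\calS_0$ and $\calS_1$ be the corresponding algebras for $s=0$ and $s=1$. We mostly suppress $\theta$ and $s$ in the notation.

Locally we trivialize $V$ by a graded frame of unit volume, with coordinates $v_j$ of weight $w_j$, and $\calA$ by $*$-isomorphisms. An \emph{operator of type $\ell$} is a differential operator whose coefficients are smooth in $(x,\theta,s)$ and polynomial in $v$, and which contains at most $\ell$ derivatives in $(x,\theta,s)$. The coefficients may be endomorphisms of $\Mat(k)$.

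Suppose that $a$ has compact support and also depends smoothly on $t$. For $s,t>0$ with $st$ small we generalize \eqref{eq:amplitude} by setting
$$K(a)(x,\exp_xv)=s^{-n}t^{-Q}a(x,s^{-1}\delta_t^{-1}v,t)\,\kappa(x,\exp_xv).$$
Write $\exp_x^*dy=J(x,w)\,dw$, so that $J(x,0)=1$. With the notation of Lemma \ref{lem:nu} we have $K(a)K(b)=K(a\star b)$, where
\begin{equation}\label{eq:star}
(a\star b)(x,v)=\int_{V_x} a(x,w)\,\kappa(x,y)\,b(y,\Pi\nu)\,\kappa(y,z)\,\kappa(x,z)^{-1}J(x,s\delta_tw)\,dw .
\end{equation}
By that lemma $a\star b$ is smooth and compactly supported up to $s=0$ and $t=0$, and it equals $a*b$ at $t=0$. The derivations $t\partial_t$ and $s\partial_s$ of the kernels correspond to
$$D=t\partial_t-Q-\sum_jw_jv_j\partial_{v_j},\qquad D'=s\partial_s-n-\sum_jv_j\partial_{v_j}.$$

\begin{lemma}\label{lem:algebra}
Taylor expansion of \eqref{eq:star} at $t=0$ defines an associative product $\star$ on $\calB=\calS[[t]]$ which reduces to $*$ modulo $t$. The operators $D$, $D'$ and $\partial_\theta$ are commuting derivations of $\calB$. The map
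$$\bar\tau\Big(\sum_jt^ja_j\Big)=s^{-n}\int_Z\tr a_Q(x,\theta,s,0)\,dx\,d\theta$$
is a trace with values in $s^{-n}C^\infty([0,1])$, and $\bar\tau D=\bar\tau\partial_\theta=0$, $\bar\tau D'=s\partial_s\bar\tau$.
\end{lemma}

\begin{proof}
Let $a,b$ be compactly supported and independent of $t$. Differentiating \eqref{eq:star} in $t$ at $t=0$ produces derivatives of $b$ at $(x,w^{-1}\cdot_sv)$, multiplied by polynomials in $(v,w)$. These are also polynomials in $(w,w^{-1}\cdot_sv)$. So each Taylor coefficient of $a\star b$ is, locally in $x$, a finite sum of terms $La*L'b$ with operators $L,L'$ of finite type. It therefore extends continuously to $\calS\times\calS$, and we extend $\star$ bilinearly over $\cz[[t]]$.

Associativity, the Leibniz rules and the identity
\begin{equation}\label{eq:trace}
\int_X\tr(a\star b)(x,0)\,dx=\int_X\tr(b\star a)(x,0)\,dx
\end{equation}
hold for compactly supported elements, because they hold for the kernels when $s,t>0$. They pass to Taylor series, and then to $\calB$ by density. The remaining statements are immediate from the formulas for $D$ and $D'$.
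\end{proof}

The product is bilinear over $C^\infty([0,1])$. Restriction to $s=1$ and Taylor expansion at $s=0$ therefore give algebras $\calB_1=\calS_1[[t]]$ and $\calB_0=\calS_0[[s,t]]$, with homomorphisms from $\calB$ to both. Taylor expansion of amplitudes is a homomorphism $\calJ[e^{\pm i\theta}]\to\calB_1$. It is compatible with $D$, $\partial_\theta$ and $\bar\tau$.

\subsection{Extension of $K$-classes}

For $a\in\calS$ let $\|a\|$ be the supremum over $(x,\theta,s)$ of the norm of left convolution by $a$ on $L^2(V_x,\calA_x)$. Let $A$ and $A_1$ be the resulting $C^*$-completions of $\calS$ and $\calS_1$. The next lemma is well known for a single nilpotent group. We include a proof since here the group law varies.

\begin{lemma}\label{lem:spectral}
The inclusions $\calS^+\subset A^+$ and $\calS_1^+\subset A_1^+$ induce isomorphisms on $K_0$.
\end{lemma}

\begin{proof}
We treat $\calS$; the other case is the same. It suffices to show that $\sum_{j\ge1}a^j$ converges in $\Mat_N(\calS)$ whenever $a\in\Mat_N(\calS)$ and $\|a\|<1$. Indeed, by density $\Mat_N(\calS^+)$ is then closed under inversion in $\Mat_N(A^+)$. Being a Fr\'echet algebra with a finer topology, it is closed under holomorphic functional calculus \cite{Sch92}. A dense subalgebra with this property has the same $K_0$, see \cite[Section 5.1]{Bl98}. Replacing $\calA$ by $\Mat_N(\calA)$ we may assume $N=1$.

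We work over a compact coordinate patch of the parameters $u=(x,\theta,s)$. Let $[\alpha]$ be the weighted degree of the monomial $v^\alpha$. The group law is polynomial and commutes with $\delta_t$. This gives the rules
\begin{align}
v^\alpha(f*g)&=f*v^\alpha g+\sum_{[\gamma]<[\alpha]}c_{\beta\gamma}(u)\,v^\beta f*v^\gamma g,\label{eq:r1}\\
\partial_{v_i}(f*g)&=\sum v^\beta f*Lg,\label{eq:r2}\\
\partial_{u_i}(f*g)&=\partial_{u_i}f*g+f*\partial_{u_i}g+\sum v^\beta f*Lg,\label{eq:r3}
\end{align}
with finite sums and operators $L$ of type $0$.

Fix $\rho$ with $\|a\|<\rho<1$. We show by induction on $\ell\ge0$ that
\begin{equation}\label{eq:decay}
\sup|L(a^j)|=O(\rho^j)\quad\text{for every $L$ of type $\ell$.}
\end{equation}
Since $\|\cdot\|$ is dominated by the $L^1$-norm, \eqref{eq:decay} implies $\|L(a^j)\|=O(\rho^j)$. Assume \eqref{eq:decay} for all types less than $\ell$; for $\ell=0$ this is no assumption.

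First let $T=v^\alpha\partial_u^\mu$ with $|\mu|=\ell$. By \eqref{eq:r1} and \eqref{eq:r3},
$$T(a^j)=a*T(a^{j-1})+\sum L(a)*L'(a^{j-1}),$$
where each $L'$ is of type less than $\ell$ or equals $v^\gamma\partial_u^\mu$ with $[\gamma]<[\alpha]$. A second induction, on $[\alpha]$, gives $\|T(a^j)\|\le\|a\|\,\|T(a^{j-1})\|+O(\rho^j)$. Hence $\|T(a^j)\|=O(\rho^j)$.

Now let $L$ be any operator of type $\ell$, with scalar coefficients without loss of generality. Apply the three rules to $a^j=(a*a^{j-2})*a$. Then $L(a^j)$ becomes a sum of terms $L_1(a)*L_2(a^{j-2})*L_3(a)$, with operators independent of $j$, in which $L_2$ is of type less than $\ell$ or is one of the operators $T$. The estimate $\sup|f*h*g|\le C\sup_u\|f\|_{L^2}\,\|h\|\,\sup_u\|g\|_{L^2}$ yields \eqref{eq:decay}. So the series converges in every seminorm of $\calS$.
\end{proof}

\begin{proposition}\label{prop:extend}
Restriction to $s=1$ maps $K_0(\calB^+)$ onto $K_0(\calB_1^+)$.
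\end{proposition}

\begin{proof}
By \eqref{eq:lift} and Lemma \ref{lem:spectral} it is enough to show that the kernel of $A\to A_1$ has trivial $K$-theory. Nilpotent groups are amenable. So $A$ is the section algebra of a continuous field over $Z\times[0,1]$ with fibres $C^*(V_x,\cdot_s)\otimes\calA_x$, see \cite[Section 5]{LR01}. For closed $C\subset Z$ let $I(C)$ be the algebra of sections over $C\times[0,1]$ that vanish at $s=1$. We have to show that $K_*(I(Z))=0$.

If $C=\{(x,\theta)\}$ is a point we argue as in \cite{Ni03}. Choose ideals $0=\mathfrak g_0\subset\dots\subset\mathfrak g_n=V_x$ with $\dim\mathfrak g_j=j$. They are ideals for each bracket $s[\,\cdot\,,\cdot\,]$. The group $(\mathfrak g_j,\cdot_s)$ is a semidirect product of $(\mathfrak g_{j-1},\cdot_s)$ with $\rz$, and the action depends continuously on $s$. Thus $I(C)$ arises from the contractible algebra $C_0([0,1))\otimes\Mat(k)$ by $n$ crossed products with $\rz$. Connes' isomorphism $K_i(B\rtimes\rz)\cong K_{i+1}(B)$ from \cite{Co81} gives $K_*(I(C))=0$.

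We now prove $K_*(I(C))=0$ for all $C$ homeomorphic to a compact polyhedron, by induction on the dimension $d$. Let $C$ be a $d$-cube with halves $C'$ and $C''$. The Mayer--Vietoris sequence and the induction hypothesis give $K_*(I(C))\cong K_*(I(C'))\oplus K_*(I(C''))$. A non-zero class would therefore remain non-zero on a nested sequence of boxes $C_i$ shrinking to a point. The inductive limit of the $I(C_i)$ is the algebra of that point, so this contradicts the continuity of $K$-theory. A general polyhedron is treated by attaching its $d$-simplices one at a time, again using Mayer--Vietoris. Since $Z$ can be triangulated, the proof is complete.
\end{proof}

\section{Polynomial forms on jet bundles}\label{sec:jets}

In this section $Z$ is any closed manifold. Let $Y\to Z$ be a graded real vector bundle with dilations $\delta_t$, whose total space is oriented and of dimension $m$. Let $M\to Z$ be a smooth fibre bundle with connected fibres and a section $p_\infty$. A \emph{field} is a smooth map $p:Y\to M$ over $Z$ that agrees with $p_\infty$ outside a compact set. In a family of fields this set is required to be locally uniform in the parameters. A \emph{variation} of $p$ is a compactly supported vertical vector field along $p$.

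Let $J^k$ be the manifold of $k$-jets of maps $Y\to M$ over $Z$, with projection $\varpi:J^k\to M$. We use coordinates $y=(z,\xi)$ on $Y$, with $\xi$ linear and adapted to the grading, and $(z,u)$ on $M$. They give coordinates $(z,\xi,u^a_I)$ on $J^k$. A complex differential form on some $J^k$ is called \emph{polynomial} if, locally over $M$, its coefficients are polynomials in $\xi$ and in the $u^a_I$ with $|I|\ge1$, with coefficients smooth in $(z,u)$. This does not depend on the coordinates. We identify forms with their pull-backs to higher jet bundles.

We use the standard bigrading of the variational bicomplex, cf.\ \cite{Ta79,An89}. Let $\Omega^{i,q}$ be the polynomial forms of degree $i$ in the $dy^j$ and of degree $q$ in the contact forms $\vartheta^a_I=du^a_I-\sum_ju^a_{Ij}\,dy^j$. Then $d=d_H+d_V$ with anticommuting differentials of bidegrees $(1,0)$ and $(0,1)$, and $d_H\vartheta^a_I=\sum_jdy^j\wedge\vartheta^a_{Ij}$. An element $\omega\in\Omega^{i,q}$ assigns to $p$ and variations $W_1,\dots,W_q$ an $i$-form $\omega(p;W_1,\dots,W_q)$ on $Y$. In this way $\Omega^{i,q}$ is the space of alternating $q$-linear differential operators with polynomial coefficients, and $d_H$ is, up to sign, the exterior derivative on $Y$.

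For smooth coefficients the following lemma is classical. We check that the primitives can be chosen polynomial.

\begin{lemma}\label{lem:exact}
\begin{itemize}
\item[(a)] Let $q\ge1$ and $i<m$. If $\omega\in\Omega^{i,q}$ and $d_H\omega=0$, then $\omega\in d_H\Omega^{i-1,q}$, where $\Omega^{-1,q}=0$.
\item[(b)] If $\omega\in\Omega^{m,2}$ and $\int_Y\omega(p;W_1,W_2)=0$ for all fields and variations, then $\omega\in d_H\Omega^{m-1,2}$.
\item[(c)] Every closed polynomial form on $J^k$ equals $\varpi^*\Theta_0+d\Lambda$, with a form $\Theta_0$ on $M$ and a polynomial form $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Filter $\Omega^{i,q}$ by the level $\ell=|I_1|+\dots+|I_q|$ of the products $\vartheta^{a_1}_{I_1}\wedge\dots\wedge\vartheta^{a_q}_{I_q}$. The filtration is independent of the coordinates, and $d_H$ raises the level by at most one. In a chart, identify these products with antisymmetric tensors in $\cz[\zeta^{(1)},\dots,\zeta^{(q)}]\otimes(\cz^d)^{\otimes q}$, where $\zeta^{(l)}\in\cz^m$ and $d$ is the fibre dimension of $M$. On the top level $d_H$ does not differentiate the coefficients. It acts as multiplication by
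$$\sum_{j=1}^m\big(\zeta^{(1)}_j+\dots+\zeta^{(q)}_j\big)\,dy^j .$$
This is the Koszul complex of $m$ independent linear forms, which is exact in degrees less than $m$. So is its antisymmetric part, which is a direct summand.

Hence, if $\omega$ is $d_H$-closed of level $\ell$, each chart carries a polynomial form $\eta$ of level $\ell-1$ such that $\omega-d_H\eta$ has level less than $\ell$. This property is preserved when the local forms are patched by a partition of unity on $M$. Induction on $\ell$ proves (a).

(b) Use a partition of unity on $M$ and integrate by parts in each chart. This gives
$$\omega(p;W_1,W_2)=\langle W_1,G(p;W_2)\rangle+d\big(\eta(p;W_1,W_2)\big),$$
where $G$ and $\eta$ are differential operators with polynomial coefficients and $W_1$ is not differentiated in the first term. The hypothesis implies $G(p;W_2)=0$ for all $p$ and $W_2$. As the fibres of $M$ are connected, every jet is the jet of a field, so $G=0$. Antisymmetrizing $\eta$ proves (b).

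(c) The polynomial forms on $J^k$ are the global sections of a complex of fine sheaves on $M$, which contains the de Rham complex of $M$. In a chart, the homotopy operator for the linear contraction of the variables $\xi$ and $u^a_I$, $|I|\ge1$, preserves polynomial forms. So the inclusion is a quasi-isomorphism of complexes of fine sheaves. It therefore induces an isomorphism on the cohomology of global sections.
\end{proof}

\begin{theorem}\label{thm:laurent}
Let $\Delta\in\Omega^{m,1}$ and put $\beta_p(W)=\int_Y\Delta(p;W)$. Assume that
\begin{equation}\label{eq:closed}
\partial_1\big(\beta_p(\partial_2p)\big)=\partial_2\big(\beta_p(\partial_1p)\big)
\end{equation}
for every two-parameter family of fields. Let $p$ be a field and $p_t=p\circ\delta_t$, $t>0$. Then there is a Laurent polynomial $h$ with $\beta_{p_t}(\partial_tp_t)=h'(t)$.
\end{theorem}

\begin{proof}
Any two variations of a field are tangent to a two-parameter family. So \eqref{eq:closed} says that $d_V\Delta$ satisfies the hypothesis of Lemma \ref{lem:exact}(b). With $\Delta_1=\Delta$ we obtain $\Delta_2\in\Omega^{m-1,2}$ such that $d_V\Delta_1+d_H\Delta_2=0$. Then $d_Hd_V\Delta_2=0$. By Lemma \ref{lem:exact}(a) we can continue and find $\Delta_q\in\Omega^{m+1-q,q}$ with
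$$d_V\Delta_q+d_H\Delta_{q+1}=0\quad(1\le q\le m),\qquad d_V\Delta_{m+1}=0 .$$
Thus $\sum_q\Delta_q$ is a closed polynomial $(m+1)$-form on some $J^k$. By Lemma \ref{lem:exact}(c) it equals $\varpi^*\Theta_0+d\Lambda$.

Pull this identity back by $\gamma:Y\times\rz_+\to J^k$, $\gamma(y,t)=j^kp_t(y)$. Contact forms pull back to multiples of $dt$, so $\gamma^*\Delta_q=0$ for $q\ge2$. The map $\varpi\gamma(y,t)=p(\delta_ty)$ factors through $Y$, which has dimension $m$, while $\Theta_0$ has degree $m+1$. Hence $\gamma^*\varpi^*\Theta_0=0$, and
$$\gamma^*\Delta=d\,\gamma^*\Lambda .$$
The $m$-form $(j^kp_\infty)^*\Lambda$ on $Y$ is closed. Its pull-back to $Y\times\rz_+$ agrees with $\gamma^*\Lambda$ outside a compact subset of $Y$, locally uniformly in $t$. By Stokes' theorem, $\beta_{p_t}(\partial_tp_t)$ is therefore, up to a fixed sign, the derivative of
$$h(t)=\int_Y\Big((j^kp_t)^*\Lambda-(j^kp_\infty)^*\Lambda\Big).$$
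Substitute $y\mapsto\delta_t^{-1}y$ in this integral. The arguments $z$ and $u$ of the coefficients of $\Lambda$ become independent of $t$. The variable $\xi$, the derivatives $u^a_I$ and the volume element are multiplied by integer powers of $t$. Since $\Lambda$ is polynomial and $p$ has compact image, $h$ is a Laurent polynomial.
\end{proof}

\section{Vanishing of the noncommutative residue}

\begin{theorem}\label{thm:vanish}
Let $X$ be a closed filtered manifold and $F$ a $*$-convolution bundle. Then $\WRes(P)=0$ for every projection $P\in\Mat_N(L^0_H(X,F))$. In other words, the map
$$\WRes:K_0\big(L^0_H(X,F)\big)\to\cz$$
vanishes identically.
\end{theorem}

\begin{proof}
Passing to $\Mat_N(F)$ we may assume $N=1$.

\emph{Step 1: Reduction to $s=0$.} Formula \eqref{eq:c} also defines $c$ on projections over $\calB_1^+$ and $\calB^+$. By Lemma \ref{lem:bianchi}(b) it is a homomorphism on $K_0(\calB_1^+)$, and by Proposition \ref{prop:loop} the number $2\pi i\,\WRes(P)$ lies in its image. In view of Proposition \ref{prop:extend} it suffices to show that, for every projection $f$ over $\calB^+$, the function $c(f)\in s^{-n}C^\infty([0,1])$ vanishes at $s=1$.

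Lemma \ref{lem:bianchi}(a) for the derivations $D$, $\partial_\theta$, $D'$ and Lemma \ref{lem:algebra} give $s\partial_sc(f)=0$. So $c(f)$ is constant, and it equals the constant term of its Laurent expansion at $s=0$. This term is the value, on the image of $f$, of the homomorphism
$$c_0:K_0(\calB_0^+)\to\cz,\qquad c_0(e)=\tau_0\big(e\star[De,\partial_\theta e]_\star\big),$$
where $\tau_0\big(\sum s^it^ja_{ij}\big)=\int_Z\tr a_{nQ}(x,\theta,0)\,dx\,d\theta$. We shall show that $c_0=0$.

\emph{Step 2: Removing $t$ from the product.} By Fourier transformation in $v$ we regard $\calS_0$ as the algebra of rapidly decreasing sections of $\calA$ over $Y=V^*\times S^1$, with the pointwise product. Note that $Y\cong T^*X\times S^1$ is oriented, whether or not $X$ is. The derivation $D$ becomes $t\partial_t+\sum_jw_j\xi_j\partial_{\xi_j}$.

Put $t=1$ in \eqref{eq:star} and expand at $s=0$. As in the proof of Lemma \ref{lem:algebra}, each coefficient is locally a finite sum of terms $La*L'b$, now with the abelian convolution. After Fourier transformation we obtain an associative product
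$$a\,\#\,b=ab+\sum_{j\ge1}s^jC_j(a,b)$$
on $\calS_0[[s]]$, where the $C_j$ are bidifferential operators with coefficients polynomial in $\xi$ and independent of $\theta$. By \eqref{eq:trace},
$$T\Big(\sum_js^jb_j\Big)=(2\pi)^{-n}\int_Y\tr b_n\,d\xi\,dx\,d\theta$$
is a trace for $\#$, and clearly $T\partial_\theta=0$.

The kernel $K(a)$ at $(s,t)$ is the kernel of $t^{-Q}a(x,\delta_t^{-1}v)$ at $(s,1)$. On the Fourier side this rescaling is $a\mapsto a\circ\delta_t$. For $t>0$, and $a,b$ independent of $s$ and $t$, the coefficient of $s^j$ in \eqref{eq:star} is therefore
$$C_j(a\circ\delta_t,b\circ\delta_t)\circ\delta_t^{-1}.$$
This is a Laurent polynomial in $t$. As it is smooth at $t=0$, it is a polynomial. It follows that $\calS_0[t][[s]]$ is a subalgebra of $\calB_0$, and that for each $t>0$
$$\sigma_t:\big(\calS_0[t][[s]],\star\big)\to\big(\calS_0[[s]],\#\big),\qquad\sigma_t(a)(\xi)=a(\delta_t\xi,s,t),$$
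is a homomorphism. Moreover $\sigma_t(Da)=t\partial_t\sigma_t(a)$, and $\tau_0(a)$ is the constant term of the Laurent polynomial $T(\sigma_ta)$.

\emph{Step 3: The variational argument.} By \eqref{eq:lift} we have $K_0(\calB_0^+)\cong K_0(\calS_0^+)$. This group is generated by projections $p:Y\to\Mat_N(\calA)$, $N\geq 1$, that equal a constant projection $p_\infty\in\Mat_N(\cz)$ outside a compact set. Indeed, given any projection over $\calS_0^+$, cut off its rapidly decreasing part far out and apply the holomorphic functional calculus pointwise. The result is uniformly close to the given projection, hence conjugate to it over $\calS_0^+$.

Such a $p$ is a field in the sense of Section \ref{sec:jets}. Here $M\to Z$ is the bundle of all projections in $\Mat_N(\calA_x)$ having the same rank as $p_\infty$; its fibres are connected manifolds. For any field $p$ let $\eps=\eps(p)$ be the projection \eqref{eq:lift} formed with $\#$. For a variation $W$ let $\dot\eps$ be the derivative of $\eps$ in the direction $W$, and put
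$$\beta_p(W)=T\big(\eps\,\#\,[\dot\eps,\partial_\theta\eps]_\#\big).$$
Each coefficient of $\eps$ is a polynomial in $\xi$, in the entries of $p$ and in finitely many of their derivatives, with coefficients smooth on $Z$. So $\beta_p(W)=\int_Y\Delta(p;W)$ with some $\Delta\in\Omega^{m,1}$, $m=2n+1$. Apply Lemma \ref{lem:bianchi}(a) to the algebra of smooth two-parameter families in $\calS_0[[s]]$, with the derivations $\partial_1,\partial_2,\partial_\theta$ and the trace $T$. Since $T\partial_\theta=0$, this gives \eqref{eq:closed}.

Finally let $e$ be the projection \eqref{eq:lift} formed from $p$ with the product $\star$. It has entries in $\calS_0[t][[s]]^+$, it represents the class of $p$ in $K_0(\calB_0^+)$, and $\sigma_t(e)=\eps(p_t)$ with $p_t=p\circ\delta_t$. By Step 2, $c_0(e)$ is the constant term of
$$T\Big(\sigma_t\big(e\star[De,\partial_\theta e]_\star\big)\Big)=t\,\beta_{p_t}(\partial_tp_t).$$
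By Theorem \ref{thm:laurent} the right hand side equals $t\,h'(t)$ for a Laurent polynomial $h$. It has no constant term, so $c_0(e)=0$.
\end{proof}

For the trivial filtration the theorem says that the map $K^0(S^*X,\pi^*\calA)\to\cz$ of \cite{SS10} is zero on every closed manifold. For $F=E\boxtimes E^*$ and a hyperplane bundle it answers the question of \cite{Po08}.

\begin{corollary}
On a closed manifold with a hyperplane bundle $H$, every projection of order zero in the Heisenberg calculus has zero noncommutative residue. In particular, the invariants that \cite{Po08} attaches to the projections of the $\bar\partial_b$-complex, to the generalized Szeg\H{o} projections of any level, and to the projections of the Rumin complex all vanish.
\end{corollary}

Recall that a differential operator on a filtered manifold is a \emph{Rockland operator} if its principal symbol is injective on the smooth vectors of every non-trivial irreducible unitary representation of every osculating group.

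\begin{corollary}
Let $B$ be a formally self-adjoint Rockland differential operator of Heisenberg order $d>0$, acting on sections of a hermitian vector bundle over a closed filtered manifold. Then the meromorphic continuation of
$$\eta_B(z)=\sum_{\lambda\ne0}\mathrm{sign}(\lambda)\,|\lambda|^{-z},$$
where $\lambda$ runs through the eigenvalues of $B$ with multiplicity, is regular at $z=0$.
\end{corollary}

\begin{proof}
By \cite[Theorem 2]{DH20} the operator $\mathrm{sign}(B)=B(B^2)^{-1/2}$, taken to be zero on $\ker B$, has order zero in the calculus. The function $\eta_B$ has at most a simple pole at zero, and $d\cdot\mathrm{res}_{z=0}\eta_B$ is the noncommutative residue of $\mathrm{sign}(B)$ in the normalization of \cite{DH20}; see \cite[Section 2, Proposition 1 and Remark 1]{Ha25}. The kernel of $B$ is finite dimensional and consists of smooth sections. So $\frac12(1+\mathrm{sign}(B))$ is a projection modulo smoothing operators. Since $\WRes(1)=0$, Theorem \ref{thm:vanish} gives $\WRes(\mathrm{sign}(B))=0$.
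\end{proof}

\end{document}
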